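# A spectral gap for Brownian loops in a compact Lie group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that pinned Wiener measure on the loops of a compact Lie group satisfies a Poincaré inequality on every homotopy class. For simply connected groups we also prove that the logarithmic Sobolev inequality fails. More precisely, the least energy of a normalized function supported on a set of measure $\varepsilon$ has order $\sqrt{\log(1/\varepsilon)}\,\log\log(1/\varepsilon)$. The main step establishes the concentration of random loops near short, constant speed representatives for reweighted measures. As an application, closed polygons can be sampled at a rate independent of the number of vertices.

## 1. Introduction

Whether the Ornstein–Uhlenbeck operator on a loop space has a spectral gap is a basic question of infinite dimensional analysis. A gap is the first step toward an $L^2$ Hodge theory, and it controls the speed at which dynamics on loops reach equilibrium. For Gaussian measures it follows from the logarithmic Sobolev inequality [10]. The standard curved example is the Brownian bridge in a compact simply connected Lie group.

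For this example Gross proved a logarithmic Sobolev inequality with an added unbounded potential [11], and showed that only constants have zero energy [12]. Later work gave a weak form of the gap [1], a gap for a reweighted measure [9], and a logarithmic Sobolev inequality for the heat kernel measure of the loop group [6]. Over Riemannian manifolds there are local gaps [8], a gap for hyperbolic space [4], and weak Poincaré inequalities under positive Ricci curvature [5]. Eberle [7] found compact simply connected manifolds with no gap. To our knowledge, neither the Poincaré nor the logarithmic Sobolev inequality had been decided for the bridge measure itself, even in $SU(2)$. We prove the first and disprove the second.

A related concentration result appears in the work of Arnold, Baryshnikov and Mileyko [2]. They show that a random closed polygon in a homotopy class of a punctured plane is very likely to lie near the shortest loop. Their idea is to compare the closed polygon with an open one having independent steps, and to compute the cost of each shape by exponential tilting. Two features turn out to be expensive: varying speed and excess length.

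Concentration of one measure cannot give a gap, since a test function $F$ may live on a very unlikely set. We show that the same two features remain expensive after reweighting by $F^2$, with the cost now measured by the energy of $F$. Loops without these features are then compared with open paths. Polygons in a tube around a long geodesic show that the resulting estimate is sharp.

Several tools are borrowed. Our infinitesimal form of tilting is the ground state transformation familiar from the Witten Laplacian [18]. The way we close an open path comes from [11]. The passage from a confining bound to a functional inequality follows the Lyapunov method [3], and test functions near a repeated closed geodesic appear in [7].

Section 2 collects background, and Section 3 states the results. Section 4 applies them to sampling. The proofs are gathered in Section 5, and Section 6 lists some remaining questions.

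## 2. Preliminaries

### 2.1. Paths and loops in a compact group

Let $G$ be a compact, connected, simply connected matrix group of dimension $d>0$, with identity $\mathbf 1$. Its Lie algebra satisfies $[\mathfrak g,\mathfrak g]=\mathfrak g$. Fix an Ad-invariant inner product on $\mathfrak g$, and fix $\rho>0$ with $12\rho$ less than the injectivity radius. Positive constants $c,C,R_0$ depend only on these data and may change between lines. Paths are defined on $[0,1]$; other time intervals amount to rescaling the inner product.

Let $\beta$ be a Brownian motion in $\mathfrak g$, and solve $d\gamma=\gamma\circ d\beta$, $\gamma_0=\mathbf 1$. Write $\mathbb E$ for expectation and $p_t$ for the density of $\gamma_t$ with respect to normalized Haar measure. The function $p_t$ is smooth, positive and invariant under conjugation.

Let $\nu_a$ be the law of $\gamma$ given $\gamma_1=a$, with expectation $\mathbb E_a$. For $0=t_0<\dots<t_n=1$, the vertices $g_i=\gamma_{t_i}$ have density
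$$
w(g)=p_1(a)^{-1}\prod_{i=1}^n p_{t_i-t_{i-1}}(g_ig_{i-1}^{-1}),\qquad g_0=\mathbf 1,\quad g_n=a. \tag{1}
$$

Let $H$ be the space of absolutely continuous $h:[0,1]\to\mathfrak g$ with $h_0=0$ and $\|h\|^2=\int|\dot h|^2<\infty$. Let $H_0=\{h\in H:h_1=0\}$. A *cylinder function* has the form $F=f(\gamma_{t_1},\dots,\gamma_{t_{n-1}})$ with $f$ smooth. Define
$$
\partial_hF(\gamma)=\frac{d}{ds}\Big|_{s=0}F(e^{sh}\gamma)=\langle DF,h\rangle ,
$$
and let $D_0F$ be the projection of $DF\in H$ onto $H_0$. If $\nabla_if\in\mathfrak g$ is the gradient for left multiplication in the $i$th variable, then
$$
|D_0F|^2=\sum_{i,j}K_{ij}\langle\nabla_if,\nabla_jf\rangle,\qquad K_{ij}=\min(t_i,t_j)-t_it_j. \tag{2}
$$
The *energy* of $F$ is $\mathcal E_a(F)=\mathbb E_a|D_0F|^2$. This is the form studied in [11, 12]. It is closable, and we use the same symbol for its closure, a conservative symmetric Dirichlet form.

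### 2.2. Random open paths

Let $\mathbb D^\infty$ be the algebra of Malliavin smooth functionals of $\beta$, and let $\mathbf D_t$ be the Malliavin derivative [16]. We extend $D$, $D_0$ and $\partial_h$ to $\mathbb D^\infty$ by setting $\frac{d}{dt}(DF)_t=\operatorname{Ad}_{\gamma_t}\mathbf D_tF$.

The process $b_t=\int_0^t\operatorname{Ad}_{\gamma_s}d\beta_s$ is a Brownian motion, and $d\gamma=(\circ\, db)\gamma$. Fix a Borel version of $b$ as a function of $\gamma$, and put
$$
\sigma^2=\int_0^1|b_t-tb_1|^2dt,\qquad \ell^2=|b_1|^2+\sigma^2,\qquad I(h)=\int_0^1\langle\dot h,db\rangle .
$$
For a smooth path, $\sigma=0$ means that the path is a constant speed geodesic, and then $\ell$ is its length. We therefore regard $\ell$ as a coarse length. For $x\in\mathfrak g$ write
$$
(T_x\gamma)_t=e^{tx}\gamma_t,\qquad M_x=\exp\big(\langle x,b_1\rangle-|x|^2/2\big).
$$

**Proposition 1.** *Let $F\in\mathbb D^\infty$, $h\in H$ and $x\in\mathfrak g$.*

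1. *$\mathbb E\,\partial_hF=\mathbb E[I(h)F]$.*
2. *$\partial_hb_t=h_t+\int_0^t[h_s,db_s]$. Moreover, $|Db_1|\le C(1+\ell)$ and $|D\ell^2|\le C\ell(1+\ell)$.*
3. *$\mathbb E[\Phi\circ T_x]=\mathbb E[\Phi M_x]$ for Borel $\Phi\ge0$. Moreover, $|\ell\circ T_x-\ell|\le C|x|(1+\ell)$ almost surely.*
4. *For every $s>0$, $\;\mathbb EF^2\le\frac2s\,\mathbb E|DF|^2+e^s(\mathbb E|F|)^2$.*

### 2.3. Ergodicity and defective inequalities

We use three results from the literature. In the first, a *finite energy* path is an absolutely continuous path from $\mathbf 1$ with square integrable speed.

**Theorem A** (Malliavin–Malliavin [14], Gross [11, 12]). *Left or right multiplication by a finite energy path takes $\nu_a$ to a measure equivalent to the bridge measure with the new endpoint. For $h\in H_0$, the densities arising from left multiplication by $e^{sh}$, $0\le s\le1$, are bounded in $L^2(\nu_a)$. The left action of the group of finite energy loops is ergodic for $\nu_{\mathbf 1}$.*

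**Theorem B** (Wang [17], extending Miclo [15]). *Let $\mathcal E$ be a conservative symmetric Dirichlet form on a probability space, vanishing only on constants. Suppose that $\|F\|_2^2\le C_1\mathcal E(F)+C_2\|F\|_1^2$ on its domain, for some finite $C_1,C_2$. Then $\mathcal E$ satisfies a Poincaré inequality.*

The third is a consequence of the heat kernel expansion, with derivatives, away from the cut locus [13]. For $|z|\le8\rho$ and $0<t\le1$,
$$
p_t(e^z)\le Ct^{-d/2}e^{-|z|^2/2t},\qquad |\nabla\log p_t(e^z)+z/t|\le C. \tag{3}
$$

Theorem A has the following standard consequence.

**Lemma 1.** *If $\mathcal E_a(F)=0$, then $F$ is $\nu_a$-almost surely constant.*

## 3. Typical loops and the spectral gap

Our main result is the following.

**Theorem 1.** *For every $a\in G$ there is $\lambda_a>0$ such that*
$$
\lambda_a\operatorname{Var}_{\nu_a}(F)\le\mathcal E_a(F)
$$
*for all $F$ in the domain of $\mathcal E_a$.*

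For a group that is not simply connected, one has to fix a homotopy class.

**Corollary 1.** *Consider any compact connected Lie group with a bi-invariant metric. Its Brownian loop measure, conditioned on a homotopy class, satisfies a Poincaré inequality for the gradient (2). One constant works for all classes.*

We can also determine how much stronger an inequality is possible. Put
$$
\Lambda_a(\varepsilon)=\inf\{\mathcal E_a(F):\ \mathbb E_aF^2=1,\ \nu_a(F\ne0)\le\varepsilon\}.
$$

**Theorem 2.** *For all $a\in G$ and all sufficiently small $\varepsilon>0$,*
$$
c\sqrt{\log(1/\varepsilon)}\,\log\log(1/\varepsilon)\le\Lambda_a(\varepsilon)\le C\sqrt{\log(1/\varepsilon)}\,\log\log(1/\varepsilon).
$$

**Corollary 2.** *For no $a\in G$ are there finite constants $C_1,C_2$ such that*
$$
\mathbb E_a[F^2\log F^2]\le C_1\mathcal E_a(F)+C_2\quad\text{whenever }\mathbb E_aF^2=1 .
$$

Thus the potential in Gross's inequality cannot be replaced by a bounded one. Theorem 1 and the lower bound in Theorem 2 both come from one estimate.

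**Proposition 2.** *For all $a\in G$, $R\ge R_0$ and $F$ in the domain of $\mathcal E_a$,*
$$
\mathbb E_aF^2\le\frac{C}{R\log R}\,\mathcal E_a(F)+e^{CR^2}(\mathbb E_a|F|)^2 .
$$

Its key ingredient is the following concentration lemma. It is stated for open paths, but uses only derivatives that keep the endpoint fixed.

**Lemma 2.** *For $F\in\mathbb D^\infty$ put $Q_m(F)=\mathbb E|D_0F|^2+m\,\mathbb EF^2$. Then, for every integer $m\ge2$,*
$$
\mathbb E[\sigma^2F^2]\le d\,Q_1(F),\qquad \mathbb E[\ell F^2]\le\frac{C}{\log m}\,Q_m(F).
$$

So under a probability density $F^2$ with $\mathbb E|D_0F|^2\le m$, a typical path deviates from constant velocity by $O(\sqrt m)$ and has coarse length $O(m/\log m)$. Paths of bounded coarse length are handled by releasing the endpoint.

**Lemma 3.** *Let $F$ be a cylinder function and $R\ge R_0$. For almost every $a$,*
$$
\mathbb E_a[F^2;\,\ell\le R/2]\le\tfrac14\mathbb E_aF^2+R^{-2}\mathcal E_a(F)+e^{CR^2}(\mathbb E_a|F|)^2 .
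$$

The upper bound in Theorem 2 comes from polygons near a long geodesic.

**Lemma 4.** *For all $a\in G$ and all integers $n\ge C$ there is a cylinder function $F$ with*
$$
\mathbb E_aF^2=1,\qquad \nu_a(F\neq0)\le e^{-\rho^2n^2},\qquad \mathcal E_a(F)\le Cn\log n .
$$

## 4. Sampling closed polygons

In computations a loop is replaced by its vertices at the times $t_i=i/n$, whose density is (1). Two natural diffusions on $G^{n-1}$ are reversible for this density. Their generators are
$$
\mathcal L_nf=\sum_{i,j}K_{ij}\big(\nabla_i\cdot\nabla_jf+\langle\nabla_i\log w,\nabla_jf\rangle\big)
$$
and the operator $\mathcal L_n^{\rm loc}$ obtained by replacing $K$ with the identity matrix. The first moves the vertices together. In the second, each vertex responds only to its two neighbours.

**Proposition 3.** *For every $n\ge2$, the spectral gap of $\mathcal L_n$ is at least $\lambda_a$, and that of $\mathcal L_n^{\rm loc}$ is at least $4\lambda_a/n$.*

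In particular, the first diffusion converges to equilibrium in $L^2$ at an exponential rate that does not deteriorate as the polygon is refined.

## 5. Proofs

### 5.1. Properties of the path and loop measures

*Proof of Proposition 1.* For $s\le t$, the derivative $\mathbf D_s\gamma_t$ in the direction $v\in\mathfrak g$ is $(\operatorname{Ad}_{\gamma_s}v)\gamma_t$. Hence the two definitions of $D$ agree on smooth functions of finitely many vertices. Part 1 is the duality between $\mathbf D$ and the Itô integral, applied to the adapted process $\operatorname{Ad}_{\gamma}^{-1}\dot h$.

Differentiating the integral that defines $b$ gives
$$
\partial_hb_t=h_t+\int_0^t[\dot h_s,b_t-b_s]\,ds=h_t+\int_0^t[h_s,db_s].
$$
The quantity $\ell$ is a Hilbert norm of $b$, equivalent to $|b_1|+\|b\|_{L^2}$. By the middle expression, this norm of $\partial_hb$ is at most $C\|h\|(1+\ell)$. Part 2 follows.

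The path $T_x\gamma$ is driven by $tx+\int_0^t\operatorname{Ad}_{e^{sx}}db_s$, a Brownian motion with drift $x$. The Cameron–Martin formula gives the first claim of part 3. The second follows from
$$
b_t\circ T_x-b_t=tx+(\operatorname{Ad}_{e^{tx}}-1)b_t-\int_0^t\operatorname{Ad}_{e^{sx}}[x,b_s]\,ds .
$$

For part 4, assume $\mathbb EF^2=1$. Since $|DF|$ is the norm of the Malliavin derivative, Jensen's inequality and the Gaussian logarithmic Sobolev inequality [10] give
$$
-2\log\mathbb E|F|\le\mathbb E[F^2\log F^2]\le2\,\mathbb E|DF|^2 .
$$
Thus either $e^s(\mathbb E|F|)^2\ge1$ or $2\,\mathbb E|DF|^2\ge s$. ∎

*Proof of Lemma 1.* Take cylinder functions $F_j\to F$ in $L^2(\nu_a)$ with $\mathcal E_a(F_j)\to0$. For $h\in H_0$,
$$
F_j(e^h\gamma)-F_j(\gamma)=\int_0^1(\partial_hF_j)(e^{sh}\gamma)\,ds .
$$
By Theorem A and Cauchy–Schwarz we may pass to the limit in $L^1$, so $F(e^h\gamma)=F(\gamma)$ almost surely.

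The group of finite energy loops is connected, because $G$ is simply connected. The loops $e^h$ fill a neighbourhood of its identity, so they generate it. Choose a finite energy path $k$ ending at $a$. The function $\gamma\mapsto F(\gamma k)$ is defined $\nu_{\mathbf 1}$-almost everywhere and is invariant under the left action. By Theorem A it is constant, and hence so is $F$. ∎

### 5.2. The main results

We first deduce the results of Section 3 from Lemmas 2–4.

*Proof of Proposition 2.* Fix a cylinder function $F$ and let $m=\lceil R\rceil$. Apply Lemma 2 to $F\psi(\gamma_1)$, with $\psi$ an arbitrary smooth function. Since $D_0\psi(\gamma_1)=0$, we obtain, for almost every $a$,
$$
\mathbb E_a[F^2;\,\ell>R/2]\le\frac2R\,\mathbb E_a[\ell F^2]\le\frac{C}{R\log R}\mathcal E_a(F)+\frac{C}{\log R}\mathbb E_aF^2 .
$$
For large $R_0$ the last coefficient is at most $1/4$. Add Lemma 3 and absorb $\frac12\mathbb E_aF^2$ on the left. This proves the proposition for almost every $a$.

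By (1) and (2), every term of the resulting inequality is continuous in $a$. It therefore holds for all $a$, and it extends to the whole domain by closure. ∎

*Proof of Theorem 1.* Take $R=R_0$ in Proposition 2, and apply Lemma 1 and Theorem B. ∎

*Proof of Corollary 1.* The universal cover is a Riemannian product $G\times\mathbb R^k$, where $G$ is compact and simply connected, possibly trivial. A homotopy class lifts to the paths with a fixed endpoint $(a,v)$, where $a$ lies in the finite centre of $G$.

The lifted measure is the product of $\nu_a$ and a Euclidean bridge measure, whose gap is $1$. The squared gradient is the sum of the two partial squared gradients. The Poincaré inequality tensorizes, and only finitely many constants $\lambda_a$ occur. ∎

*Proof of Theorem 2.* If $\mathbb E_aF^2=1$ and $\nu_a(F\ne0)\le\varepsilon$, then $(\mathbb E_a|F|)^2\le\varepsilon$. In Proposition 2 choose $R$ so that $\varepsilon e^{CR^2}=1/2$. This gives $\mathcal E_a(F)\ge cR\log R$, which is the lower bound. For the upper bound, use Lemma 4 with $n=\lceil\rho^{-1}\sqrt{\log(1/\varepsilon)}\,\rceil$. ∎

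*Proof of Corollary 2.* By Jensen's inequality, the functions of Lemma 4 satisfy $\mathbb E_a[F^2\log F^2]\ge\rho^2n^2$. Their energy is $O(n\log n)$. ∎

### 5.3. Tilting, opening and tubes

*Proof of Lemma 2.* Let $h\in H_0$ be piecewise smooth. By Proposition 1(2) and the invariance of the inner product,
$$
\partial_hI(h)=\|h\|^2-\int_0^1\langle[h,\dot h],db\rangle .
$$
Proposition 1(1), applied to $I(h)F^2$, gives
$$
\mathbb E[I(h)\,\partial_h(F^2)]=\mathbb E\big[(I(h)^2-\partial_hI(h))F^2\big].
$$
Expanding $\mathbb E(\partial_hF-\frac12I(h)F)^2\ge0$, we obtain the tilting inequality
$$
\mathbb E(\partial_hF)^2\ge\mathbb E\Big[\Big(\tfrac14I(h)^2-\tfrac12\|h\|^2+\tfrac12\int_0^1\langle[h,\dot h],db\rangle\Big)F^2\Big]. \tag{4}
$$

*Step 1: varying velocity is expensive.* Fix $t\in[0,1]$ and a unit vector $x$, and take $h_s=(\min(s,t)-st)x$. Then $[h,\dot h]=0$, $\|h\|^2\le1/4$ and $I(h)=\langle x,b_t-tb_1\rangle$. Thus (4) gives
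$$
\mathbb E[\langle x,b_t-tb_1\rangle^2F^2]\le Q_1(F).
$$
Summing over an orthonormal basis $e_1,\dots,e_d$ and integrating in $t$ proves the first claim.

*Step 2: a long geodesic can be shortened.* Fix unit vectors $x,y$ and put $z=[x,y]$. The circular perturbations
$$
h^k_t=\frac{\sin(2\pi kt)\,x+(1-\cos(2\pi kt))\,y}{2\pi k},\qquad k\ge1,
$$
are orthonormal in $H_0$ and satisfy
$$
[h^k,\dot h^k]=\frac{1-\cos(2\pi kt)}{2\pi k}\,z .
$$
Sum (4) over $k\le m$, discard the terms $I(h^k)^2$, and use Bessel's inequality. The result is
$$
\Big(\sum_{k\le m}\frac1{4\pi k}\Big)\mathbb E[\langle z,b_1\rangle F^2]\le Q_m(F)+\mathbb E[I(\eta)F^2],
$$
where $\eta\in H_0$ is given by
$$
\dot\eta_t=\sum_{k\le m}\frac{\cos(2\pi kt)}{4\pi k}\,z .
$$
We have $\|\eta\|\le C$ uniformly in $m$. Hence $\mathbb E[I(\eta)F^2]=2\,\mathbb E[F\partial_\eta F]\le CQ_1(F)$.

Interchanging $x$ and $y$ changes the sign of $z$. Since brackets span $\mathfrak g$, we conclude that
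$$
\big|\mathbb E[\langle e_i,b_1\rangle F^2]\big|\le\frac{C}{\log m}Q_m(F)\qquad(1\le i\le d) \tag{5}
$$
for every $F\in\mathbb D^\infty$.

*Step 3: removing the signs.* Put $\theta_i=\langle e_i,b_1\rangle/\sqrt{1+\ell^2}\in\mathbb D^\infty$. Then $|\theta_i|\le1$, and $|D\theta_i|\le C$ by Proposition 1(2). Therefore $Q_m((1\pm\theta_i)F)\le CQ_m(F)$. Moreover,
$$
\sum_i\langle e_i,b_1\rangle\big((1+\theta_i)^2-(1-\theta_i)^2\big)=\frac{4|b_1|^2}{\sqrt{1+\ell^2}} .
$$
Applying (5) to the functions $(1\pm\theta_i)F$ gives
$$
\mathbb E\Big[\frac{|b_1|^2}{\sqrt{1+\ell^2}}F^2\Big]\le\frac{C}{\log m}Q_m(F).
$$
Finally,
$$
\ell\le\frac{|b_1|^2}{\sqrt{1+\ell^2}}+\sqrt{1+\sigma^2},\qquad \sqrt{1+\sigma^2}\,\log m\le m+\sigma^2 .
$$
Together with Step 1, these bounds prove the second claim. ∎

*Proof of Lemma 3.* Disintegrate Proposition 1(3) over the endpoint. By Fubini's theorem, almost every $a$ has the following property. For almost every $x$,
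$$
p_1(a)\,(T_x)_*\nu_a=p_1(e^xa)\,M_x\,\nu_{e^xa}, \tag{6}
$$
and the bound on $|\ell\circ T_x-\ell|$ holds $\nu_a$-almost surely. Fix such an $a$.

If an open path ends at $\gamma_1=e^\xi a$ with $|\xi|<\rho$, close it by setting $\hat\gamma=T_{-\xi}\gamma$. This path ends at $a$. Write $\hat\Phi(\gamma)=\Phi(\hat\gamma)$. Let $j(x)\,dx$ be Haar measure in exponential coordinates. Integrating (6) in $x$ gives, for Borel $\Phi\geq0$,
$$
\mathbb E[\Phi M_\xi;\,|\xi|<\rho]=p_1(a)\int_{|x|<\rho}\mathbb E_a[\Phi\circ T_x]\,j(x)\,dx .
$$

For $k=1,2$ let $U_k=\{|\xi|\le k/R,\ \ell\le kR\}$. If $R_0$ is large, then $|\log M_\xi|\le5$ on $U_2$. Also, $\ell(\gamma)\le R/2$ and $|x|\le1/R$ imply $\ell(T_x\gamma)\le R$, outside the null sets above. The functions $p_1$ and $j$ are bounded above and below on the relevant sets. Consequently,
$$
\mathbb E[\hat\Phi;U_1]\ge cR^{-d}\,\mathbb E_a[\Phi;\,\ell\le R/2],\qquad
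\mathbb E[\hat\Phi;U_2]\le CR^{-d}\,\mathbb E_a\Phi . \tag{7}
$$

Next we compare gradients. For $h\in H$, let $\xi_s$ be the value of $\xi$ at $e^{sh}\gamma$. Closing this path produces
$$
t\mapsto\big(e^{-t\xi_s}e^{sh_t}e^{t\xi}\big)\hat\gamma_t .
$$
The factor in parentheses equals $\mathbf 1$ when $s=0$, and also when $t=0$ or $t=1$. Since $|\partial_h\xi|\le C|h_1|$, its derivative at $s=0$ is an element of $H_0$ of norm at most $C\|h\|$. Thus
$$
|D\hat F|(\gamma)\le C|D_0F|(\hat\gamma).
$$

Choose a smooth $\chi:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[4,\infty)$. Define
$$
\Psi=\hat F\,\chi(R^2|\xi|^2)\,\chi(\ell^2/R^2),
$$
extended by zero where $\xi$ is undefined. Then $\Psi\in\mathbb D^\infty$, it equals $\hat F$ on $U_1$, and it vanishes outside $U_2$. By Proposition 1(2),
$$
|D\Psi|^2\le C\big(|D_0F|^2+R^2F^2\big)(\hat\gamma)\,1_{U_2}.
$$
Apply Proposition 1(4) to $\Psi$, use (7), and divide by $cR^{-d}$:
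$$
\mathbb E_a[F^2;\,\ell\le R/2]\le\frac Cs\big(\mathcal E_a(F)+R^2\,\mathbb E_aF^2\big)+Ce^s(\mathbb E_a|F|)^2 .
$$
Taking $s=4CR^2$ finishes the proof. ∎

*Proof of Lemma 4.* We construct a random polygon near a geodesic and take $F^2$ to be its density relative to (1), with $t_i=i/n$.

*Step 1: the polygon.* The element $a$ lies in a maximal torus, and its logarithms in that torus form a coset of a lattice. So for $n\ge C$ there is $Z\in\mathfrak g$ with $e^{nZ}=a$ and $4\rho\le|Z|\le6\rho$.

On sequences $x=(x_i)_{i\in\mathbb Z/n}$ in $\mathfrak g$ consider the norm
$$
\|x\|_*^2=\sum_i|x_i|^2+n\sum_{r=1}^{n-1}\frac1{r^2}\sum_i|x_{i+r}-x_i|^2 .
$$
At frequency $k$, with $|k|\le n/2$, this quadratic form has eigenvalue
$$
1+4n\sum_{r=1}^{n-1}r^{-2}\sin^2(\pi kr/n)\ge1+4|k| .
$$
Indeed, for $k\ne0$ there are at least $n/(4|k|)$ indices $r\le n/(2|k|)$, and each has $|\sin(\pi kr/n)|\ge2|k|r/n$.

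Let $x$ be Gaussian with density proportional to $e^{-\|x\|_*^2/2}$, conditioned on $x_0=0$. Write $\mathsf E$ for its expectation. Conditioning decreases covariance, so
$$
\mathsf E|x_i|^2\le C\frac{\log n}{n},\qquad \mathsf E\|x\|_*^2=d(n-1). \tag{8}
$$
Define
$$
\kappa(v)=\exp\Big(\frac{\rho v}{\sqrt{1+|v|^2}}\Big),\qquad g_i=\kappa(x_i)e^{iZ}\quad(0\le i\le n).
$$
Then $g_0=\mathbf 1$ and $g_n=a$. Let $q$ be the Haar density of $(g_1,\dots,g_{n-1})$, and put $F=\sqrt{q/w}$.

The map $\kappa$ is a diffeomorphism onto a ball. By Gaussian decay, $\sqrt q$ vanishes to infinite order at the boundary of its support. So $F$ is a cylinder function with $\mathbb E_aF^2=1$, and
$$
\mathcal E_a(F)\le\tfrac12\mathsf E|D_0\log w|^2+\tfrac12\mathsf E|D_0\log q|^2 . \tag{9}
$$

*Step 2: the density $w$ in the tube.* The increments are $g_ig_{i-1}^{-1}=\kappa(x_i)e^Z\kappa(x_{i-1})^{-1}=e^{z_i}$, where
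$$
2\rho\le|z_i|\le8\rho,\qquad |z_i-Z|\le C(|x_i|+|x_{i-1}|).
$$
By (3), on the support of $q$ and for large $n$,
$$
w\le C\big(Cn^{d/2}e^{-2\rho^2n}\big)^n\le e^{-\rho^2n^2}.
$$
This proves the bound on $\nu_a(F\ne0)$.

Put $v_i=\nabla\log p_{1/n}(e^{z_i})$. For $h\in H_0$, write $h(i)$ for its value at $i/n$. Conjugation invariance of $p_{1/n}$ and the identity $h(0)=h(n)=0$ give
$$
\partial_h\log w=\sum_{i=1}^n\langle v_i+nZ,\ h(i)-h(i-1)\rangle .
$$
Since $\sum_i|h(i)-h(i-1)|^2\le\|h\|^2/n$, it follows from (3) and (8) that
$$
\mathsf E|D_0\log w|^2\le\frac1n\sum_i\mathsf E|v_i+nZ|^2\le C+Cn\sum_i\mathsf E|x_i|^2\le Cn\log n .
$$

*Step 3: the density $q$.* In the coordinates $x$, the vector field $\partial_h$ is $Y_i=J(x_i)h(i)$. Here $J$ is the inverse of the right-trivialized differential of $\kappa$, and $J$ and its derivatives have polynomial growth.

The field $\partial_h$ preserves Haar measure. Hence $\partial_h\log q$ is, up to sign, the Gaussian divergence of $Y$. The formula for the second moment of a divergence [16] gives
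$$
\mathsf E(\partial_h\log q)^2=\mathsf E\|Y\|_*^2+\mathsf E\operatorname{tr}\big((Y')^2\big),
$$
where the Jacobian $Y'$ is block diagonal.

The $x_i$ are centred Gaussian vectors with bounded variance. The mean value theorem, Cauchy–Schwarz and the comparison of Gaussian moments therefore yield
$$
\sum_i\mathsf E|Y_i|^2+\mathsf E\operatorname{tr}\big((Y')^2\big)\le C\sum_i|h(i)|^2,
$$
$$
\mathsf E|Y_{i+r}-Y_i|^2\le C|h(i+r)-h(i)|^2+C|h(i)|^2\,\mathsf E|x_{i+r}-x_i|^2,
$$
with indices taken modulo $n$.

Now let $h$ run over an orthonormal basis of $H_0$. The kernel in (2) gives
$$
\sum_h|h(i)|^2\le d,\qquad \sum_h|h(i+r)-h(i)|^2=d\,\frac rn\Big(1-\frac rn\Big).
$$
Summing the preceding estimates and using (8), we get
$$
\mathsf E|D_0\log q|^2\le Cn+Cn\sum_{r=1}^{n-1}\frac1r+C\,\mathsf E\|x\|_*^2\le Cn\log n .
$$
The lemma follows from (9). ∎

### 5.4. Sampling closed polygons

*Proof of Proposition 3.* By (2), the Dirichlet form of $\mathcal L_n$ is the restriction of $\mathcal E_a$ to functions of the vertices. Theorem 1 gives the first claim. The matrix $K$ is positive definite with trace at most $n/4$, so $|D_0F|^2\le\frac n4\sum_i|\nabla_if|^2$. This gives the second. ∎

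## 6. Conclusion

Brownian loops in a compact Lie group have a spectral gap on each homotopy class. In the simply connected case, confining a loop near a geodesic of length $R$ costs energy of order $R\log R$, while the confining tube has probability at most $e^{-cR^2}$. The energy tends to infinity, which produces the gap. It grows more slowly than $R^2$, which rules out the logarithmic Sobolev inequality.

Two questions remain. Our use of Theorem B gives no explicit value of $\lambda_a$, and one would be useful for sampling. It is also natural to ask for a gap over simply connected manifolds of positive Ricci curvature, with the Levi-Civita gradient. Long geodesics are unstable there too, but Proposition 1(2) acquires curvature terms that our argument does not control.
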